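\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}

\title{Causal geometries and tangencies of plane curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count tangencies among solutions of a third-order ordinary differential equation. Two solutions are tangent exactly when they lie on a null geodesic of the causal geometry that Holland and Sparling \cite{HS} attach to the space of solutions. Using the ruling of the null cones together with their envelope property, we show that any $n$ circles in the plane have $O(n^{10/7+\eps})$ points of tangency. This lowers the exponent $3/2$ in Wolff's tangency problem, with no assumption on the spacing of the circles. The same bound holds locally for every third-order equation with algebraic general solution, whether or not its W\"unschmann invariant vanishes. The conjectured exponent $4/3$ remains open.
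\end{abstract}

\maketitle

\section{Introduction}
This paper is about the number of tangencies that can occur among $n$ solutions of a real differential equation
$$y'''=F(x,y,y',y'').$$
Write the general solution as
$$y=f(x;P),\qquad x\in I,\quad P\in\M,$$
where $I$ is an open interval and the space of solutions $\M$ is an open subset of $\R^3$. A {\em site} is a point $(x,y,p)$ of the jet space $J^1$, and $x$ is its {\em abscissa}. A solution $P$ passes through the site if $f(x;P)=y$ and $f_x(x;P)=p$. A {\em site of tangency} of a set of solutions is a site through which at least two of them pass.

We call the family {\em admissible} if $f$ is real-analytic and semialgebraic, and if for $P\ne Q$ the function $f(\cdot\,;P)-f(\cdot\,;Q)$ has at most two zeros in $I$, counted with multiplicity. The last condition always holds locally. The basic example is $y'''=0$, whose solutions represent the oriented circles of the plane.

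The problem for circles was posed by Wolff \cite{Wolff} as a discrete model for the circular maximal function. Adapting the partitioning method of Clarkson, Edelsbrunner, Guibas, Sharir and Welzl \cite{CEGSW}, he showed that $n$ circles, no three tangent at one point, form $O(n^{3/2+\eps})$ tangent pairs. Lattice examples have on the order of $n^{4/3}$ such pairs, and $4/3$ is conjectured to be the correct exponent. The exponent $3/2$ was later reached by several other routes. Agarwal et al.\ \cite{Agarwal} obtained it by counting lenses. Marcus and Tardos \cite{MT} obtained it for pseudo-circles, and their logarithmic factor was removed by Janzer, Janzer, Methuku and Nagy \cite{JJMN}. Ellenberg, Solymosi and Zahl \cite{ESZ} proved the bound $O(n^{3/2})$ for sites of tangency of algebraic curves of bounded degree.

Maldague and Ortiz \cite{MO} recently used decoupling to prove the bound $O(n^{25/18+\eps})$ for {\em well-spaced} circles. For such circles their bound is stronger than the one proved here. For arbitrary circles, no exponent below $3/2$ was previously known, as far as we are aware. Zahl \cite{Zahl} passed the same exponent in the related problem of unit distances in $\R^3$, by a different method.

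Our starting point is the main idea of Holland and Sparling \cite{HS}. Tangency of solutions is an incidence relation on $\M$, and it defines a {\em causal geometry}. The solutions through a site form a null geodesic. The solutions tangent to a given one form a null cone, which is ruled by null geodesics and satisfies an envelope condition. For circles this is the classical picture of light cones in Minkowski space, already used in \cite{Wolff}. The properties that we need are recalled in Section \ref{Causal}.

If the null cones are treated merely as surfaces, then partitioning $\M$ gives the exponent $3/2$. The improvement, described in Section \ref{Partition}, comes from three observations. First, a partition of degree $r$ cuts a cone into $O(r^2)$ pieces, and further cuts along $r$ null geodesics leave this estimate unchanged. Thus the solutions in one cell typically touch a given solution along a short arc only. Second, by the envelope condition they all cross one another over that arc. The given solution therefore behaves like a single point with respect to a second partition, made in the $(x,y)$-plane separately for each cell. Third, shortness must be measured along both of the curves in a tangent pair. Comparing the two measurements decides which curve is to play which role.

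These observations lead to the following theorem.

\begin{theorem}\label{main}
For every admissible family and every $\eps>0$ there is a constant $C$ such that any $n$ solutions have at most $Cn^{10/7+\eps}$ sites of tangency. In particular:
\begin{enumerate}
\item Any $n$ circles in the plane have $O(n^{10/7+\eps})$ points of tangency. If no three are mutually tangent at one point, they form $O(n^{10/7+\eps})$ tangent pairs.
\item Any $n$ horizontal lines in the real Heisenberg group have $O(n^{10/7+\eps})$ points of intersection.
\end{enumerate}
\end{theorem}

For general lines in $\R^3$, with few in any plane or regulus, the corresponding exponent is $3/2$ and is sharp \cite{GK}.

The induction requires a bipartite statement. Let $T(m,n)$ be the largest number of sites at which one of $m$ solutions touches one of $n$ others from a prescribed side; the precise definition is in Section \ref{Graphs}. Put
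\begin{equation}\label{alphabeta}
\alpha(\theta)=\frac{4\theta+1}{\theta^2+5\theta+1},\qquad
\beta(\theta)=\frac{\theta^2+4\theta}{\theta^2+5\theta+1},
\end{equation}
and
$$\Psi(m,n)=\max_{1/2\le\theta\le2}m^{\alpha(\theta)}n^{\beta(\theta)}.$$

\begin{theorem}\label{bipartite}
For every admissible family and every $\eps>0$ there is a constant $C$ such that, for all $m,n\ge1$,
$$T(m,n)\le C\bigl((mn)^\eps\,\Psi(m,n)+m+n\bigr).$$
Moreover $\Psi(n,n)=n^{10/7}$, and $\Psi(m,n)=m^{3/5}n^{4/5}$ when $n\ge m^{7/4}$.
\end{theorem}

\section{The causal geometry on the space of solutions}\label{Causal}
Fix an admissible family. Throughout, constants may depend on this family. Any other dependence is indicated.

Admissibility is no restriction locally. Suppose that $f$ is analytic and semialgebraic, and that the Wronskian $\det\partial(f,f_x,f_{xx})/\partial P$ is nonzero at $(x_0,P_0)$. For nodes $x_1,x_2,x_3$ near $x_0$, with repetitions allowed, consider the map that sends $P$ to the divided differences of $f(\cdot\,;P)$ of orders $0$, $1$, $2$. Its derivative is uniformly close to a fixed invertible matrix, so it is injective on a fixed ball about $P_0$. Hence the difference of two distinct solutions in that ball cannot have three zeros near $x_0$.\footnote{No condition is placed on the W\"unschmann invariant. For instance, the family $a+bx+cx^3$ is admissible on $x>0$ by Rolle's theorem, and its indicatrix is not a conic.}

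\subsection{Incidence relation and null cones}
Following \cite{HS}, two distinct solutions are {\em incident} if they pass through a common site. Their difference then has a zero of order exactly two and no other zero. So the site is unique, and one of the solutions lies strictly above the other away from it.

The {\em null geodesic} of a site is the set of solutions through it. It is semialgebraic. It has dimension at most one, because $P\mapsto f_{xx}(x;P)$ is injective on it. The {\em null cone} $N_Q$ is the set of solutions incident with $Q$. It is the disjoint union over $x\in I$ of the null geodesics of the sites of $Q$, with the vertex $Q$ removed. It has an upper half and a lower half, consisting of the solutions above and below $Q$.

The envelope condition of \cite{HS} says that the tangent plane to a cone along the null geodesic with abscissa $x$ is the kernel of $d_Pf(x;P)$. In the admissible case it has a one-sided form. The upper half of $N_Q$ lies in the region $f(x;P)\ge f(x;Q)$, and it meets the boundary of that region exactly along that geodesic. We use this as follows.

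\begin{lemma}\label{crossing}
Let $P$ and $P'$ lie on the same half of $N_Q$, and let them be incident with $Q$ at abscissas $x<x'$. Then the graphs of $P$ and $P'$ meet at a point over the interval $(x,x')$.
\end{lemma}
\begin{proof}
On the upper half we have $f(x;P)=f(x;Q)<f(x;P')$ and $f(x';P')=f(x';Q)<f(x';P)$. On the lower half both inequalities are reversed. In either case the difference of the two solutions changes sign.
\end{proof}

\subsection{Circles and horizontal lines}\label{Circles}
An oriented circle with center $(a,b)$ and signed radius $\rho$ has the support function
$$h(\varphi)=a\cos\varphi+b\sin\varphi+\rho.$$
If $u=(\cos\varphi,\sin\varphi)$ and $u^\perp=(-\sin\varphi,\cos\varphi)$, then $(a,b)+\rho u=hu+h'u^\perp$. Suppose that two circles are tangent at $z$. Choose a common unit normal $u$ there with $\varphi\ne\pi$, and choose the signs of the radii so that $z=(a,b)+\rho u$ for both circles. Then the two support functions have the same $1$-jet at $\varphi$, and this jet determines $z$ and $u$. With $x=\tan(\varphi/2)$,
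$$(1+x^2)h=(\rho+a)+2bx+(\rho-a)x^2.$$
Thus $n$ circles give $2n$ distinct solutions of $y'''=0$. Tangencies that differ in their point or in their tangent line give different sites.

Next put $z=y-xp/2$, so that the contact form $dy-p\,dx$ becomes the Heisenberg form $dz-\frac12(p\,dx-x\,dp)$. The prolongation of $a+bx+cx^2$ becomes the line $p=b+2cx$, $z=a+bx/2$. Every horizontal line on which $x$ is not constant arises in this way, and a rotation of the $(x,p)$-plane puts any finite set of horizontal lines in this position. Points of intersection are then sites of tangency.

So the two special cases in Theorem \ref{main} follow from its first assertion, applied to the quadratic polynomials.

\section{Tangency graphs}\label{Graphs}
Let $\cP$ and $\cQ$ be finite subsets of $\M$. A {\em tangency graph} is a set $G\subset\cP\times\cQ$ of incident pairs, called edges, such that:
\begin{enumerate}
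\item Different edges have different sites.
\item Either $P$ is above $Q$ for every edge $(P,Q)$, or $P$ is below $Q$ for every edge.
\end{enumerate}
We regard $G$ as a bipartite graph, even if $\cP$ and $\cQ$ overlap. The abscissa of an edge $e$ is written $x_e$. The edges at a given vertex have different abscissas, and so they are ordered from left to right.

For real $m,n\ge0$, let $T(m,n)$ be the largest size of a tangency graph with $|\cP|\le m$ and $|\cQ|\le n$. Then $T(m,n)=T(n,m)$. Choosing one pair at each site of tangency shows that $n$ solutions have at most $T(n,n)$ such sites. Hence Theorem \ref{main} follows from Theorem \ref{bipartite}.

The first lemma goes back to Tamaki and Tokuyama \cite{TT}. We include a proof.

\begin{lemma}\label{K34}
There do not exist solutions $P_1,P_2,P_3$ and $Q_1,\dots,Q_4$ such that all the $P_i$ lie on the upper half of every $N_{Q_j}$, or all lie on the lower half, and such that no two pairs $(P_i,Q_j)$ in the same row or column have the same site. Consequently
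\begin{equation}\label{trivial}
T(m,n)\le 2n+2m^3.
\end{equation}
\end{lemma}
\begin{proof}
Suppose that the $P_i$ are above. At the abscissa of the pair $(P_i,Q_j)$, the solution $P_i$ is strictly the lowest of the three, and $Q_j$ is strictly the highest of the four. So the twelve pairs have distinct abscissas. List them from left to right.

The sequence of first indices contains no alternation $i\dots i'\dots i\dots i'$, since otherwise $P_i$ and $P_{i'}$ would cross three times. The same holds for the second indices. A sequence on $k$ symbols without such an alternation changes its symbol at most $2k-2$ times \cite{DS}. This allows at most $4+6$ changes in all, whereas each of the eleven steps in the list changes an index. The case in which the $P_i$ are below is symmetric.

In a tangency graph, therefore, three vertices of $\cP$ have at most three common neighbors. A vertex of degree $d$ satisfies $d\le 2+3\binom d3$, and summing over $\cQ$ gives \eqref{trivial}.
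\end{proof}

\subsection{Tools from real algebraic geometry}
The {\em complexity} of a semialgebraic set is a bound on the number and the degrees of the polynomials describing it. We use the following standard facts without further comment; see \cite{BPR}. Complexity stays bounded under first-order definitions and under cell decomposition. A finite set of bounded complexity has bounded size. A set of dimension $k$ and bounded complexity lies in a real variety of dimension $k$ and bounded complexity.

Write $Z(\Phi)$ for the real zero set of a polynomial $\Phi$. We need three published results.
\begin{enumerate}[(A)]
\item (Barone and Basu \cite{BB}.) Let $X\subset\R^d$ be a semialgebraic set of bounded complexity and of dimension at most $k$. If $r\ge1$ and $\deg\Phi\le r$, then $X\setminus Z(\Phi)$ has $O(r^k)$ connected components.\footnote{Their theorem bounds the number of components of all sign conditions on a variety of dimension $k$. Apply it to a variety containing $X$, using $\Phi$ and the polynomials that describe $X$.}
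\item (Guth and Katz \cite{GK} for $k=0$; Guth \cite{Guth} in general.) Given $m$ real varieties of dimension $k$ and bounded complexity in $\R^d$, and given $r\ge1$, there is a nonzero polynomial $\Phi$ of degree at most $r$ such that each component of $\R^d\setminus Z(\Phi)$ meets $O(mr^{k-d})$ of the varieties.
\item (Fox, Pach, Sheffer, Suk and Zahl \cite[Theorem 1.1]{FPSSZ}.) Take $m$ points of $\R^2$ and $n$ points of $\R^3$, and join those pairs that lie in a given semialgebraic subset of $\R^2\times\R^3$. If the resulting graph contains no $K_{k,k}$, then it has $O(m^{3/5+\eps}n^{4/5}+m+n)$ edges. The constant depends only on $k$, $\eps$ and the complexity of the subset.
\end{enumerate}

\subsection{Solutions on a surface}
A partition by a polynomial gives no information about points in its zero set, so these must be treated separately. The graph of all incident pairs may contain large complete subgraphs along null geodesics, and this prevents a direct appeal to (C).

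\begin{lemma}\label{surface}
Let $\Phi$ be a nonzero polynomial on $\R^3$ of degree at most $r$. If $G$ is a tangency graph with $\cP\subset Z(\Phi)$, $|\cP|\le m$ and $|\cQ|\le n$, then
$$|G|\le C_{r,\eps}\bigl(m^{3/5+\eps}n^{4/5}+m+n\bigr).$$
\end{lemma}
\begin{proof}
In this proof constants may depend on $r$. Put $Z=Z(\Phi)\cap\M$. Decompose $Z$ into a bounded number of cells of dimension at most two, each of which is mapped injectively into $\R^2$ by a coordinate projection. Call a site {\em special} if its null geodesic has infinitely many points in $Z$. The null geodesic of any other site has at most $c$ points in $Z$, for some constant $c\ge1$.

Let $G^*$ consist of all pairs in $\cP\times\cQ$ that are incident at a nonspecial site, with $P$ on the side prescribed by $G$. This is a semialgebraic relation of bounded complexity. We claim that no $14c+1$ points of $\cP$ are joined in $G^*$ to the same four points $Q_1,\dots,Q_4$.

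Suppose otherwise. At most six sites are shared by two of the $Q_j$. Discard the points that meet some $Q_j$ at one of these sites; there are at most $6c$ of them. Choose a remaining point $P_1$, and discard the at most $4c$ points on the four null geodesics joining it to the $Q_j$. Choose $P_2$ and discard in the same way. A point $P_3$ remains, and the three chosen points contradict Lemma \ref{K34}. This proves the claim. Applying (C) on each cell of $Z$ now bounds the number of edges of $G$ at nonspecial sites.

It remains to count edges at special sites. Let $W$ be the set of solutions that pass through infinitely many special sites. A solution outside $W$ passes through a bounded number of them, so the vertices of $\cP\setminus W$ contribute $O(m)$ edges. The set $W$ is semialgebraic of bounded complexity. If it is finite, its points contribute $O(n)$ edges, and the lemma follows.

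Suppose then that $W$ is infinite, and hence uncountable. For $Q\in W$, the set $N_Q\cap Z$ contains disjoint sets of dimension one parameterized by an interval of abscissas. It therefore has dimension two, and one half of $N_Q$ contains an open subset of a two-dimensional cell of $Z$. The cells have countable bases. So there are four points $Q_1,\dots,Q_4\in W$ whose upper half-cones, or whose lower half-cones, all contain one nonempty open subset $U$ of a two-dimensional cell. Finitely many null geodesics cannot cover $U$. We may thus choose $P_1,P_2,P_3\in U$ successively, avoiding null geodesics exactly as before. This again contradicts Lemma \ref{K34}.
\end{proof}

\section{Partitioning the null cones}\label{Partition}
\subsection{The ruling}
Let $\Phi$ be a nonzero polynomial on $\R^3$ of degree at most $r$, where $r\ge1$. From now on, a {\em cell} is a connected component of $\R^3\setminus Z(\Phi)$. A null cone meets $O(r^2)$ cells. The next lemma shows that it costs little to keep track of the abscissa as well.

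\begin{lemma}\label{ruling}
Let $Q\in\M$, and divide $I$ into $j$ open intervals by removing $j-1$ points. Consider the pairs $(\sigma,J)$, consisting of a cell and one of these intervals, such that some $P\in\sigma$ is incident with $Q$ at an abscissa in $J$. The number of such pairs is $O(r^2+jr)$.
\end{lemma}
\begin{proof}
Put
$$X=\{(x,P)\in I\times\M \mid f(x;P)=f(x;Q),\ f_x(x;P)=f_x(x;Q)\}.$$
The fibers of $X\to I$ are null geodesics, so $X$ has dimension at most two. Its complexity is bounded independently of $Q$. Let $X^\circ$ be the part of $X$ on which $\Phi(P)\ne0$. By (A), the set $X^\circ$ has $O(r^2)$ components, and each fiber of $X^\circ\to I$ has $O(r)$ components.

Each component of $X^\circ$ projects into a single cell, and it projects onto a connected subset of $I$. If that subset meets $k$ of the intervals $J$, then the component meets at least $k-1$ of the fibers over the removed points. Each of these fibers meets $O(r)$ components of $X^\circ$. The sum of $k$ over all components is therefore $O(r^2+jr)$.
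\end{proof}

\subsection{The recurrence}
Combining Lemma \ref{ruling} with Lemma \ref{crossing} gives the main step of the proof. It is essential that the constant $C_1$ below does not depend on $r$ or $s$.

\begin{proposition}\label{recurrence}
There is a constant $C_1$ such that, for all real $r,s,m,n\ge1$ and all $\eps>0$,
\begin{align*}
T(m,n)\le{}& C_1\max\left\{r^3s^2\,T\Bigl(\frac{m}{r^3s},\frac{n}{rs^2}\Bigr),\ 
r^2s^3\,T\Bigl(\frac{m}{r^2s},\frac{n}{rs^3}\Bigr)\right\}\\
&+C_2\bigl(m^{3/5+\eps}n^{4/5}+m^{4/5}n^{3/5+\eps}+m+n\bigr),
\end{align*}
where $C_2$ depends on $\eps$ and on an upper bound for $r$ and $s$.
\end{proposition}

\begin{proof}
Let $G\subset\cP\times\cQ$ be a tangency graph with $|\cP|\le m$, $|\cQ|\le n$ and $E$ edges. Let $K\ge1$ be a constant, to be fixed below independently of $r$ and $s$. We may assume that
$$m,n\ge(rs)^3,\qquad E\ge K(ms+nr),$$
since otherwise $E\le C_2(m+n)$. In this proof, $O(\cdot)$ is uniform in $r$ and $s$.

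\smallskip
{\em Choosing the side.} Put
$$a=\Bigl\lceil\frac{E}{Kms}\Bigr\rceil,\qquad b=\Bigl\lceil\frac{E}{Knr}\Bigr\rceil.$$
For an edge $e=(P,Q)$, let $A(e)$ be the abscissa of the $a$-th edge after $e$ at the vertex $P$. Let $B(e)$ be the abscissa of the $b$-th edge after $e$ at the vertex $Q$. In either case the value is $+\infty$ if there is no such edge. At least half of the edges satisfy
\begin{equation}\label{short}
B(e)\le A(e),
\end{equation}
or at least half satisfy $A(e)\le B(e)$. Interchanging $(\cP,m,s,a)$ with $(\cQ,n,r,b)$ exchanges these two cases, and it also exchanges the two terms of the maximum. So we assume that at least $E/2$ edges satisfy \eqref{short}, and we obtain the first term.

\smallskip
{\em The two partitions.} Apply (B) to the points of $\cP$. This gives a polynomial $\Phi$ of degree at most $r$ with $O(r^3)$ cells, each containing $O(m/r^3)$ points of $\cP$. Discard the edges $(P,Q)$ with $P\in Z(\Phi)$. By Lemma \ref{surface}, their number is absorbed by the term with $C_2$.

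Now fix a cell $\sigma$, and consider the graphs in the $(x,y)$-plane of the solutions in $\cP\cap\sigma$. Each graph lies on an algebraic curve of bounded degree. A curve of degree $d$ contains at most $d$ graphs, as one sees on a generic vertical line. By (B) there is a nonzero polynomial $\Phi_\sigma(x,y)$ of degree at most $s$ with the following property. The complement of $Z(\Phi_\sigma)$ has $O(s^2)$ components, which we call {\em regions}, and each region meets the graphs of
\begin{equation}\label{list}
O\bigl(m/(r^3s)\bigr)
\end{equation}
solutions in $\cP\cap\sigma$.

At most $s$ of the graphs lie in $Z(\Phi_\sigma)$. Discard the edges at the corresponding vertices of $\cP$. Over all cells this removes $O(r^3sn)$ edges, which is also absorbed by the term with $C_2$.

Every other graph, being analytic and semialgebraic, meets $Z(\Phi_\sigma)$ in a finite set. By (A) this set has at most $C_0s$ points, where $C_0\ge1$ is independent of $r$, $s$ and $K$. Call the abscissas of these points the {\em marks} of the solution. Call an edge $e=(P,Q)$ {\em spoiled} if a mark of $P$ lies in $[x_e,A(e)]$. A given mark spoils at most $a+1$ edges, namely the last $a+1$ edges at $P$ that are not to its right. Since $E\ge Kms$, we have $a+1\le 3E/(Kms)$. So at most $3C_0E/K$ edges are spoiled. Fix $K=12C_0$, and discard them.

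Let $G'$ consist of the remaining edges that satisfy \eqref{short}. Then
\begin{equation}\label{remaining}
E\le 4|G'|+C_2\bigl(m^{3/5+\eps}n^{4/5}+m+n\bigr).
\end{equation}

\smallskip
{\em Grouping the edges.} At each $Q\in\cQ$, divide the edges of $G$ into consecutive {\em blocks} of $b$ edges, the last block being possibly shorter. If there are $j_Q$ blocks at $Q$, then
$$\sum_Q j_Q\le n+E/b\le n+Knr.$$
A {\em group} is a nonempty set consisting of all edges $(P,Q)\in G'$ with a given vertex $Q$, in a given block at $Q$, and with $P$ in a given cell. Apply Lemma \ref{ruling} at each $Q$, removing one point of $I$ between each two consecutive blocks. The total number of groups is then
\begin{equation}\label{groups}
\sum_Q O(r^2+j_Qr)=O(nr^2).
\end{equation}

Consider a group with vertex $Q$ and cell $\sigma$, and let $e=(P,Q)$ be its leftmost edge. Since $e$ is not spoiled, the arc of $P$ over $[x_e,A(e)]\cap I$ lies in a single region $\Omega$ of $\Phi_\sigma$. Let $e'=(P',Q)$ be any other edge of the group. It is fewer than $b$ places after $e$ at $Q$, so by \eqref{short}
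$$x_e<x_{e'}\le B(e)\le A(e).$$
By Lemma \ref{crossing}, the graph of $P'$ meets that of $P$ over $(x_e,x_{e'})$. Hence it also meets $\Omega$. We assign the whole group to the pair $(\sigma,\Omega)$.

\smallskip
{\em Counting.} For each of the $O(r^3s^2)$ pairs $(\sigma,\Omega)$, the edges in the groups assigned to it form a tangency graph. Its vertices in $\cP$ lie in $\sigma$ and their graphs meet $\Omega$, so their number is bounded by \eqref{list}. Its number of vertices in $\cQ$ is at most the number of groups assigned to it. By \eqref{groups}, these numbers add up to $O(nr^2)$.

Split each of these vertex sets in $\cP$ into $O(1)$ parts of size at most $m/(r^3s)$. Split each vertex set in $\cQ$ into as few parts as possible of size at most $n/(rs^2)$. Both of these bounds are at least $1$. Then $G'$ is a union of
$$O\Bigl(r^3s^2+\frac{nr^2}{n/(rs^2)}\Bigr)=O(r^3s^2)$$
tangency graphs, each with at most $T\bigl(m/(r^3s),n/(rs^2)\bigr)$ edges. Together with \eqref{remaining}, this proves the proposition.
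\end{proof}

\section{Recovering the exponent}\label{Exponent}
We cannot control which term of the maximum in Proposition \ref{recurrence} occurs. Repeated use of one term may make $m$ and $n$ very unequal. To compensate, we take $s=r^\theta$, with $\theta$ depending on their relative size. The two terms then become
\begin{equation}\label{steps}
r^{d_0}\,T(mr^{-d_1},nr^{-d_2}),
\end{equation}
where
$$(d_0,d_1,d_2)=(3+2\theta,\ 3+\theta,\ 1+2\theta)\quad\text{or}\quad(2+3\theta,\ 2+\theta,\ 1+3\theta).$$
Direct substitution shows that the functions \eqref{alphabeta} satisfy
\begin{equation}\label{balance}
\alpha(\theta)d_1+\beta(\theta)d_2=d_0
\end{equation}
for both triples. For $1/2\le\theta\le2$ we also have $d_1,d_2\le7$ and $d_1+d_2\ge5$.

At $\theta=1/2$, $1$ and $2$, the pair $(\alpha,\beta)$ equals $(\frac45,\frac35)$, $(\frac57,\frac57)$ and $(\frac35,\frac45)$, respectively. In particular
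\begin{equation}\label{ends}
\Psi(m,n)\ge\max\{m^{4/5}n^{3/5},\ m^{3/5}n^{4/5}\}.
\end{equation}
Let $u=\log m>0$ and $v=\log n>0$. Then
$$\frac{d}{d\theta}\bigl(u\alpha+v\beta\bigr)=\frac{v(\theta^2+2\theta+4)-u(4\theta^2+2\theta+1)}{(\theta^2+5\theta+1)^2}.$$
The ratio $(4\theta^2+2\theta+1)/(\theta^2+2\theta+4)$ is strictly increasing for $\theta>0$. It takes the values $4/7$, $1$ and $7/4$ at $\theta=1/2$, $1$ and $2$. Hence the maximum defining $\Psi(m,n)$ is attained at a unique point $\theta(m,n)$. This point is a continuous function of $v/u$, and it is constant on each side of the interval $[4/7,7/4]$. It equals $1$ when $m=n$, and it equals $2$ when $n\ge m^{7/4}$. This gives the values of $\Psi$ stated in Theorem \ref{bipartite}.

\begin{proof}[Proof of Theorem \ref{bipartite}]
Fix $\eps>0$. Choose $r\ge2$ so large that $2C_1r^{-5\eps}\le1/2$, and put $L=r^{21}$. Let $C_2$ be the constant of Proposition \ref{recurrence} for this $r$ and all $s\le r^2$. Define
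$$\mathcal{D}=\{(m,n)\mid m,n\ge1,\ n\le Lm^3,\ m\le Ln^3\}.$$
Outside $\mathcal{D}$, inequality \eqref{trivial} and the symmetry of $T$ give $T(m,n)\le4(m+n)$. So it suffices to find a constant $C$ such that
\begin{equation}\label{claim}
T(m,n)\le C(mn)^\eps\,\Psi(m,n)\qquad\text{on }\mathcal{D}.
\end{equation}
We use induction on $\lfloor\log_2 mn\rfloor$. Let $N_0$ be a large constant, depending on $r$. If $mn\le N_0$, then \eqref{claim} holds provided that $C\ge N_0$. If $m^3\le n\le Lm^3$, then \eqref{trivial} and \eqref{ends} give
$$T(m,n)\le4n\le4L^{1/5}m^{3/5}n^{4/5}\le4L^{1/5}\Psi(m,n).$$
The range $n^3\le m\le Ln^3$ is symmetric.

We may thus suppose that $mn>N_0$, $n<m^3$ and $m<n^3$. Then both $m$ and $n$ exceed $N_0^{1/4}$. By \eqref{ends}, both are at most $\Psi(m,n)$. So the term with $C_2$ in Proposition \ref{recurrence} is at most $4C_2(mn)^\eps\Psi(m,n)$.

Put $\theta=\theta(m,n)$ and $s=r^\theta$. Consider either of the terms \eqref{steps}, and write $m'=mr^{-d_1}$ and $n'=nr^{-d_2}$. For large $N_0$ we have $m',n'>1$. Since $d_1,d_2\le7$, we also have
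$$n'<m^3\le Lm'^3,\qquad m'<n^3\le Ln'^3.$$
Thus $(m',n')\in\mathcal{D}$. Moreover $m'n'\le r^{-5}mn$, so the inductive hypothesis applies to $(m',n')$.

Let $\theta'=\theta(m',n')$. The ratios $\log n'/\log m'$ and $\log n/\log m$ differ by an amount that tends uniformly to zero as $N_0\to\infty$. By uniform continuity, so do $\theta'$ and $\theta$. In view of \eqref{balance}, we may fix $N_0$ so that
$$r^{d_0-\alpha(\theta')d_1-\beta(\theta')d_2}\le2$$
in all cases. Then
$$r^{d_0}\Psi(m',n')=r^{d_0-\alpha(\theta')d_1-\beta(\theta')d_2}\,m^{\alpha(\theta')}n^{\beta(\theta')}\le2\Psi(m,n).$$
Proposition \ref{recurrence} and the inductive hypothesis now give
$$T(m,n)\le\bigl(2C_1r^{-5\eps}C+4C_2\bigr)(mn)^\eps\,\Psi(m,n).$$
This proves \eqref{claim}, with $C=\max\{N_0,4L^{1/5},8C_2\}$.
\end{proof}

Taking $m=n$ and renaming $\eps$ gives Theorem \ref{main}.

\subsection{The remaining gap}
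Theorem \ref{main} does not reach the conjectured exponent $4/3$. A standard example shows that $4/3$ would be best possible. Take the polynomials $a+bx+cx^2$ with integer coefficients satisfying $c\in\{0,1\}$, $|b|\le3N$ and $|a|\le2N^2$. There are on the order of $N^3$ of them. Each linear polynomial $g$ with $|b|\le N$ and $|a|\le N^2$ is tangent to $g+(x-j)^2$ for $1\le j\le N$. This gives on the order of $N^4$ sites, each lying on exactly two of the curves.

Over a finite field with $q$ elements, the same construction gives $2q^2$ curves with $q^3$ sites of tangency. Any exponent below $3/2$ must therefore depend on the field. Here the order of the real line is used both in the partitions and in Lemma \ref{crossing}.

The argument also relies on exact tangency and on the three-dimensional space of solutions. It does not improve the bounds of \cite{Agarwal, MT, JJMN} for lenses or for arbitrary pseudo-circles.

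\end{document}
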